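# On error terms for mean values of multiplicative functions at polynomial arguments

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ingham (1927) found the asymptotic formula for $\sum_{n\le x}\sigma(n)\sigma(n+h)$, which is known to hold with the error term $O(x^2(\log x)^2)$. We reduce this to
$$O\big(x^2(\log\log x)^{2+\varepsilon}\big).$$
We obtain the same power of $\log\log x$ for any product of values of $\varphi$ and $\sigma$ at pairwise coprime polynomials of arbitrary degrees. For high powers of $\sigma(f(n))/f(n)$, where $f$ has no rational root, we determine the exact power of $\log\log x$ in the error term. The proofs rest on an inverse theorem for sawtooth sums over arbitrary residue classes.

## 1. Introduction

Write $\varphi$ for Euler's function and $\sigma$ for the sum of divisors. Sharpening a theorem of Walfisz [16], Liu [10] showed that
$$\sum_{n\le x}\varphi(n)=\frac{3}{\pi^2}x^2+O\big(x(\log x)^{2/3}(\log\log x)^{1/3}\big).\tag{1}$$
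Montgomery [12] proved that this error term is $\Omega_\pm(x\sqrt{\log\log x})$ and conjectured that it is $O(x\log\log x)$. Balakrishnan and Pétermann [1] carried Walfisz's method over to a class of multiplicative functions, and Suzuki brought their estimates up to the strength of (1). A typical result is the following.

**Theorem A** ([14, Theorem 3]). *For each complex number $\alpha$ there are constants $c,c_r$ such that*
$$\sum_{n\le x}\Big(\frac{\sigma(n)}{n}\Big)^{\alpha}=cx+\sum_{0\le r\le \operatorname{Re}\alpha}c_r(\log x)^{\alpha-r}+O\big((\log x)^{2|\alpha|/3}(\log\log x)^{|\alpha|/3}\big).$$

These results come from Vinogradov's estimates for the phase $x/d$. If $n$ is replaced by a polynomial $f(n)$, or if several shifts are multiplied together, the phase becomes $(x-\nu)/d$, where $\nu$ is a root of a congruence modulo $d$. This is not a smooth function of $d$. Such mean values were studied by Ingham [7], Mirsky [11] and Schwarz [13], among others. For two shifts, the sharpest estimate known to us is that of Balasubramanian, Giri and Srivastav.

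**Theorem B** ([2, Theorem 2.1]). *Let $g_j(n)=\sum_{d\mid n}v_j(d)/d$, where $v_1,v_2$ are bounded, and fix $h\ge1$. Then*
$$\sum_{n\le x}g_1(n)g_2(n+h)=cx+O((\log x)^2).$$

Our purpose is to remove every power of $\log x$ from error terms of this kind. Throughout, $f_1,\dots,f_J\in\mathbb Z[t]$ are non-constant, pairwise coprime in $\mathbb Q[t]$, and positive at the positive integers. We put $f=f_1\cdots f_J$ and let $\delta$ be the density of the primes modulo which $f$ has a root. By Chebotarev's theorem, $\delta$ is the proportion of elements of the Galois group of $f$ that fix a root.

**Theorem 1.** *Let $g_1,\dots,g_J$ be complex-valued multiplicative functions such that, for some $A,C\ge1$ and all primes $p$,*
$$|g_j(p)-1|\le \frac Ap+\frac C{p^2},\qquad |g_j(p^\gamma)-g_j(p^{\gamma-1})|\le \frac{C}{p^{\gamma}}\quad(\gamma\ge2).\tag{G}$$
*If $f$ has a rational root, assume that $A=1$. Put $G(n)=\prod_jg_j(f_j(n))$. Then there is a constant $c$ such that, for $\varepsilon>0$ and $16\le x\le x'\le2x$,*
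$$\sum_{x<n\le x'}G(n)=c(x'-x)+O\big((\log\log x)^{\max(2,A\delta)+\varepsilon}\big).$$
*If $f$ has no rational root, then $\sum_{n\le x}G(n)-cx$ satisfies the same bound. The implied constants depend only on the $f_j$ and on $A,C,\varepsilon$.*

For the classical functions this takes the following form.

**Theorem 2.** *Let each of $\Phi_1,\dots,\Phi_J$ be $\varphi$ or $\sigma$. Then there is a constant $c$ such that*
$$\sum_{n\le x}\Phi_1(f_1(n))\cdots\Phi_J(f_J(n))=cx^{\deg f+1}+O\big(x^{\deg f}(\log\log x)^{2+\varepsilon}\big).$$

When $A\delta\ge2$, the exponent in Theorem 1 is best possible.

**Theorem 3.** *Suppose that $f$ has no rational root and $\alpha\ge2/\delta$. Let $G(n)$ be $(\sigma(f(n))/f(n))^\alpha$ or $(f(n)/\varphi(f(n)))^\alpha$, with mean value $c$, and put $E(x)=\sum_{n\le x}G(n)-cx$. Then*
$$\limsup_{x\to\infty}\frac{\log|E(x)|}{\log\log\log x}=\alpha\delta .$$

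These theorems compare with the earlier ones as follows.

1. Theorem B does not need multiplicativity, and [2] proves it uniformly in $h$. For multiplicative functions and fixed $h$, Theorem 1 replaces $\log x$ by $\log\log x$ on dyadic ranges, at the cost of $\varepsilon$ in the exponent.
2. The exponent in Theorem 2 depends neither on the degrees nor on the number of factors. The simplest case $f(t)=t$ sharpens (1).
3. No regularity of $g_j(p)$ in $p$ is assumed, whereas [14] needs a bound on its variation.
4. The condition $A=1$ for polynomials with a rational root cannot be dropped, because of the logarithmic terms in Theorem A.

**Remark 1.** We do not reach the exponent $1$ of Montgomery's conjecture. Our argument needs three large prime factors of $d$, and the moduli with only two account for $(\log\log x)^2$.

The main tool concerns residue classes with no algebraic structure. Fix an integer $k\ge2$ with $k\ge A$. A *system* assigns to each prime power $p^\gamma$ and each *label* $i\in\{1,\dots,k\}$ a class $\nu_i(p^\gamma)\bmod p^\gamma$ and a complex weight $a_i(p^\gamma)$, subject to two conditions:

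- **(S1)** $|a_i(p^\gamma)|\le k$ and $|a_i(p)|\le A+k/p$;
- **(S2)** for $p>k$, the classes $\nu_i(p)$ of non-zero weight are distinct.

A *marked modulus* $\mathfrak d$ is a positive integer $d$ together with a label for each $p^\gamma\,\|\,d$. The chosen classes combine to a class $\nu(\mathfrak d)\bmod d$, and $a(\mathfrak d)$ denotes the product of their weights. We say that a rational number $r$ *meets* $p$ if $r\equiv\nu_i(p)\pmod p$ for some $i$ with $a_i(p)\ne0$. With $\psi(t)=\{t\}-\frac12$, put
$$R_y(\xi)=\sum_{p_{\max}(d)\le y}\frac{a(\mathfrak d)}{d}\,\psi\Big(\frac{\xi-\nu(\mathfrak d)}d\Big),\qquad M_y(r)=\prod_{\substack{p\le y\\ r\text{ meets }p}}\Big(1+\frac Ap\Big).$$
Let $H(r)$ denote the height of $r$.

**Theorem 4.** *For every system, every real $\xi$ and every $y\ge4$,*
$$R_y(\xi)\ll_{k,\varepsilon}(\log y)^{\varepsilon}\max_{H(r)\le\exp((\log y)^2)}M_y([\xi]+r).$$
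*In particular, $R_y(\xi)\ll(\log y)^{A+\varepsilon}$.*

Thus $R_y$ is large only when a single rational number meets many primes. The trivial bound is $(\log y)^{kA}$. The exponent $A$ is optimal, as one sees from the jump at $\xi=0$ when the class $0\bmod p$ has weight $A$ for every $p$ and all other weights vanish.

**Remark 2.** Several ingredients of the proof are old. Splitting a large factor of the modulus into residue classes goes back to Hooley [6]. His method was extended to arbitrary classes by Kowalski and Soundararajan [9]. High moments of sums of reciprocals are the basis of Karatsuba's work [8] on short Kloosterman sums. Our count of coincidences is that of Gallagher's larger sieve [5], and Lemma 4 uses the Johnson bound argument from coding theory. We connect these by replacing an average over primes with a small random sample, a device familiar from Croot and Sisask [4]. Vinogradov's mean value theorem is not used.

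## 2. Notation

The letters $p,v,w$ denote primes, and $0<\varepsilon<1$. We write $p_{\max}(n)$ for the largest prime factor of $n$, with $p_{\max}(1)=1$. The functions $\omega$ and $\tau$ count distinct prime factors and divisors. We put $e(t)=e^{2\pi it}$, and $\bar n$ is the inverse of $n$ to the modulus in question. A congruence for a rational number includes the condition that its denominator is coprime to the modulus. Implied constants may depend on $k$ and $\varepsilon$.

The integer underlying a marked modulus is denoted by the corresponding italic letter. We set
$$\Psi(\mathfrak d)=\psi(-\nu(\mathfrak d)/d),\qquad e_h(\mathfrak d)=e(h\nu(\mathfrak d)/d).$$
At a product of marked moduli that are not pairwise coprime, both functions are defined to be $0$.

A *cell* $\mathcal C$ of *size* $P\in\{2,4,8,\dots\}$ is the set of primes in $(P,2P]$, all marked with one label. We give it the probability measure proportional to $1/p$, whose atoms are $O((\log P)/P)$. The symbols $\mathbb E$ and $\mathbb P$ refer to independent choices from cells. For $\mathfrak p\in\mathcal C$ put
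$$\alpha(\mathfrak p)=\frac{a(\mathfrak p)}{A+k/P},\qquad \lambda(\mathcal C)=\Big(A+\frac kP\Big)\sum_{P<p\le2P}\frac1p ,$$
so that $|\alpha|\le1$. We extend $\alpha$ and $\lambda$ to tuples by multiplication. For cells with a fixed label and $2\le X\le X'$, the estimates of Chebyshev and Mertens give
$$\lambda(\mathcal C)\ll\frac1{\log P},\qquad \sum_{X\le P\le X'}\lambda(\mathcal C)\le A\log\frac{\log X'}{\log X}+O(1).\tag{2}$$

Let $\mathbf C=(\mathcal C_1,\dots,\mathcal C_s)$ denote an ordered tuple of cells, of sizes $P_1,\dots,P_s$. With $\kappa=2k^2$ we have
$$\sum_{p_{\max}(d)\le y}\frac{2^{\omega(d)}|a(\mathfrak d)|}{d}\ll(\log y)^\kappa,\qquad \sum_{s\ge0}\frac1{s!}\sum_{\mathbf C:\,P_i\le y}\lambda(\mathbf C)\ll(\log y)^\kappa .\tag{3}$$
For large $z$, Rankin's trick with exponent $1/\log z$ gives
$$\sum_{p_{\max}(b)\le z,\ b>Q}\frac{|a(\mathfrak b)|}b\ll Q^{-1/\log z}(\log z)^{O(1)}.\tag{4}$$

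Given a power of two $z$, we factor $\mathfrak d=\mathfrak b\mathfrak m$, where $b$ consists of primes $\le z$ and $m$ of primes $>z$. Listing the prime factors of $m$ in every order, we write the terms of $\sum a(\mathfrak d)\Psi(\mathfrak d)/d$ with square-free $m$ as
$$\sum_{s\ge0}\frac1{s!}\sum_{\mathbf C}\lambda(\mathbf C)\Sigma(\mathbf C),\qquad \Sigma(\mathbf C)=\sum_{p_{\max}(b)\le z}\frac{a(\mathfrak b)}b\,\mathbb E\,\alpha(\mathfrak p_1)\cdots\alpha(\mathfrak p_s)\Psi(\mathfrak b\mathfrak p_1\cdots\mathfrak p_s),\tag{5}$$
where all cells have size at least $z$.

Finally, for cells $\mathbf U=(\mathcal U_1,\dots,\mathcal U_j)$ of sizes $U_i$ and for $Y\ge2$, put
$$\Theta=\Theta(\mathbf U;Y)=\prod_{i=1}^j\frac{4j\log U_i}{\log Y}.$$

## 3. Exponential sums over products of primes

In this section $L$ is sufficiently large, $Z\ge L^{50}$, and $\mathfrak b$ is any marked modulus. Let $\mathcal U_1,\dots,\mathcal U_j,\mathcal V,\mathcal W$ be cells of sizes $U_1,\dots,U_j,V,W\ge Z$, where $j\ge0$. Suppose that
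$$V\le W^{1/2},\qquad 2\le Y\le W^{1/3},\qquad 2^{j+2}bU_1\cdots U_jVW\le D\le e^L .$$
We write $\mathfrak u=\mathfrak p_1\cdots\mathfrak p_j$ with $\mathfrak p_i\in\mathcal U_i$. Here $\alpha$ may be any function on marked primes with $|\alpha|\le1$. Let $\mathcal N\subset\mathcal V\times\mathcal W$ satisfy the following condition.

**(N)** Let $\mathfrak w\in\mathcal W$, and let $r\equiv\nu(\mathfrak w)\pmod w$ be a rational number with $|r|\le DY^2$ and denominator at most $W^2$. Then at most $Z^{2/3}$ elements $\mathfrak v$ satisfy both $(\mathfrak v,\mathfrak w)\in\mathcal N$ and $r\equiv\nu(\mathfrak v)\pmod v$.

**Lemma 1.** *For $1\le|h|\le Z$,*
$$\mathbb E_{\mathfrak v,\mathfrak w}1_{\mathcal N}\big|\mathbb E_{\mathfrak u}\alpha(\mathfrak u)e_h(\mathfrak{buvw})\big|\ll\mathbb P(\mathcal N)(\log Z)\Theta^{1/100}+Z^{-1/100}.$$

*Proof.* By conjugation we may take $h>0$. Put
$$K_i=\Big[\frac{\log Y}{j\log 2U_i}\Big],\qquad K=\prod_i\max(1,K_i)\ge\Theta^{-1}.$$
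It suffices to prove the bound with $K^{-1}$ in place of $\Theta$. This is trivial if $K<(\log Z)^3$, so assume the contrary. Then some $K_i$ is positive, and hence $Y\ge Z$.

By the triangle inequality we may fix the primes $\mathfrak p_i$ with $K_i=0$ and absorb them into $\mathfrak b$. The inequality $4bVW\le D$ remains true. We may therefore assume that all $K_i\ge1$, and we have
$$\prod_i(2U_i)^{K_i}\le Y,\qquad \sum_iK_i\le L .$$
Set $K_0=\min(K,Z)$, $\theta=K_0^{-1/100}$ and $q=\lceil2\log Z/\log K_0\rceil$. Then $q\le\log Z\le K_0^{1/2}$ and $Z^2\le K_0^q\le Z^3$. Hence
$$(q/K)^q\le Z^{-1},\qquad\theta^{-2q}\le Z^{3/50}.\tag{6}$$

*Sampling.* For each $i$, choose $K_i$ independent elements $\mathfrak p_{i,1},\dots,\mathfrak p_{i,K_i}$ of $\mathcal U_i$. Each of the $K$ indices $\mathbf n=(n_i)$, $1\le n_i\le K_i$, gives a product $\mathfrak u_{\mathbf n}=\prod_i\mathfrak p_{i,n_i}$. The inner average in the lemma is the expectation, over the sample, of
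$$S(v,w)=\frac1K\sum_{\mathbf n}\alpha(\mathfrak u_{\mathbf n})e_h(\mathfrak b\mathfrak u_{\mathbf n}\mathfrak{vw}).$$
So it suffices to bound the expectation of $1_{\mathcal N}|S|$.

Fix the sample. Call $v$ or $w$ *usable* if it does not divide $b$ and does not occur in the sample. Pairs containing an unusable prime contribute $O(L^2/Z)$. From now on all averages are restricted to usable primes, without renormalizing.

Let $\beta_w\in[0,bw)$ be congruent to $h\nu(\mathfrak{bw})$ modulo $bw$. For a marked prime with $p\nmid bw$, put
$$t_{\mathfrak p}(w)=(h\nu(\mathfrak p)-\beta_w)\overline{bw}\bmod p .$$
The *type* $\mathbf t(w)$ of $w$ is the list of the $t_{\mathfrak p}(w)$ for the sampled primes not dividing $b$. There are at most $Y$ types.

In a non-zero term of $S$ we have $h\nu(\mathfrak{buvw})\equiv\beta_w+bwt\pmod{buvw}$, where $t\equiv t_{\mathfrak p}(w)\pmod p$ for each $p\mid uv$. Therefore
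$$e_h(\mathfrak{buvw})=e\Big(\frac{t\bar v}{u}\Big)e\Big(\frac{t\bar u}{v}\Big)+O(1/Z).$$
The first factor depends on $w$ only through its type. Thus
$$S(v,w)=S_{\mathbf t(w),v}(t_{\mathfrak v}(w))+O(1/Z),\qquad S_{\mathbf t,v}(t)=\frac1K\sum_{\mathbf n}c_{\mathbf n}(\mathbf t,v)\,e\Big(\frac{t\bar u_{\mathbf n}}v\Big),$$
with $|c_{\mathbf n}|\le1$.

Let $\mathcal E(\mathbf t,v)$ be the set of $t\bmod v$ with $|S_{\mathbf t,v}(t)|>\theta$. Let $\Pi$ be the probability that $(\mathfrak v,\mathfrak w)\in\mathcal N$ and $t_{\mathfrak v}(w)\in\mathcal E(\mathbf t(w),v)$. Then
$$\mathbb E_{\mathfrak v,\mathfrak w}1_{\mathcal N}|S|\le\theta\,\mathbb P(\mathcal N)+\Pi+O(L^2/Z).\tag{7}$$

*The sets $\mathcal E$ are small.* Let $\rho(v)$ be the proportion of the tuples $(\mathbf n_1,\dots,\mathbf n_{2q})$ for which
$$\sum_{l\le q}\frac1{u_{\mathbf n_l}}-\sum_{l>q}\frac1{u_{\mathbf n_l}}\tag{8}$$
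is congruent to $0$ modulo $v$. Taking the $2q$-th moment of $S_{\mathbf t,v}$ and using orthogonality, we find for every type that
$$|\mathcal E(\mathbf t,v)|\le v\theta^{-2q}\rho(v).\tag{9}$$

The tuples whose last $q$ entries are a permutation of the first $q$ have proportion at most $(q/K)^q\le 1/Z$. For any other tuple, (8) is a non-zero multilinear polynomial of degree at most $L$ in the independent variables $1/p_{i,n}$. It vanishes with probability $O(L^2/Z)$ over the sample. Indeed, as in the Schwartz–Zippel lemma, write it as $XP_1+P_0$ with $P_1$ a non-zero polynomial of lower degree. If $P_1$ does not vanish, at most one value of $X$ gives zero, and this value has probability $O(L/Z)$. Induction on the degree proves the claim.

If (8) does not vanish, its numerator is at most $2qY$ in absolute value, and so has at most $L$ prime factors in $\mathcal V$. Altogether,
$$\mathbb E_{\text{sample}}\mathbb E_v\,\rho(v)\ll L^2/Z.\tag{10}$$

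*Coincidences are rare.* Let $\pi(\mathbf t)$ be the probability that $w$ has type $\mathbf t$. Let $\pi(\mathbf t,v,t)$ be the probability that, in addition, $(\mathfrak v,\mathfrak w)\in\mathcal N$ and $t_{\mathfrak v}(w)=t$. We sum only over types that occur. By the Cauchy–Schwarz inequality and (9),
$$\Pi^2\le2V\theta^{-2q}\big(\mathbb E_v\rho(v)\big)\,\Delta,\qquad \Delta=\mathbb E_v\sum_{\mathbf t}\frac1{\pi(\mathbf t)}\sum_{t\bmod v}\pi(\mathbf t,v,t)^2 .\tag{11}$$
Opening the square gives
$$\Delta=\mathbb E_{w,w'}\frac{1_{\mathbf t(w)=\mathbf t(w')}}{\pi(\mathbf t(w))}\;\mathbb P_v\big((\mathfrak v,\mathfrak w),(\mathfrak v,\mathfrak w')\in\mathcal N,\ t_{\mathfrak v}(w)=t_{\mathfrak v}(w')\big).$$
For given $w$, the event $|w-w'|\le W/(LYV)$ has probability $O(1/(YV))$, because $LYV\le W$. Since $\mathbb E_w\,\pi(\mathbf t(w))^{-1}\le Y$, these pairs contribute $O(1/V)$ to $\Delta$.

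For any other pair, put
$$r=\frac{\beta_ww'-\beta_{w'}w}{h(w'-w)}.$$
Its denominator is at most $W^2$, and $|r|\le4bW\cdot LYV\le DY^2$. Since $w\nmid h(w'-w)$, we have $r\equiv\nu(\mathfrak w)\pmod w$. If $v\nmid w'-w$, the equation $t_{\mathfrak v}(w)=t_{\mathfrak v}(w')$ is equivalent to $r\equiv\nu(\mathfrak v)\pmod v$. By (N), at most $Z^{2/3}+L$ primes $v$ are counted. The weight $1_{\mathbf t(w)=\mathbf t(w')}/\pi(\mathbf t(w))$ has mean at most $1$, so $\Delta\ll Z^{2/3}L/V$.

Combining this with (6), (10) and (11), we obtain
$$\mathbb E_{\text{sample}}\Pi\ll\big(L^3Z^{3/50+2/3-1}\big)^{1/2}\le Z^{-1/10}.$$
Since $\theta\le K^{-1/100}+Z^{-1/100}$, the lemma follows from (7). ∎

We pass from exponentials to the sawtooth function in the usual way.

**Lemma 2.** *Under the same hypotheses,*
$$\mathbb E_{\mathfrak v,\mathfrak w}1_{\mathcal N}\big|\mathbb E_{\mathfrak u}\alpha(\mathfrak u)\Psi(\mathfrak{buvw})\big|\ll\mathbb P(\mathcal N)(\log Z)^2\Theta^{1/100}+Z^{-1/200}.$$

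*Proof.* By Vaaler's theorem [15, Theorem 18], there are coefficients $c_h\ll1/|h|$ and $c'_h\ll1/Z$ such that
$$\Big|\psi(t)-\sum_{0<|h|\le Z}c_he(ht)\Big|\le\sum_{|h|\le Z}c'_he(ht)$$
for all real $t$. Apply Lemma 1 with $\alpha$ to the terms on the left, and with $|\alpha|$ to the terms $h\ne0$ on the right. The term $h=0$ contributes $O(1/Z)$. ∎

The next lemma will be used to sum over cells.

**Lemma 3.** (i) *For $0<\eta\le1/2$, $Y\ge2$ and $j\ge0$,*
$$\frac1{j!}\sum_{\mathbf U:\,U_i\le Y^6}\lambda(\mathbf U)\Theta(\mathbf U;Y)^\eta\ll_\eta2^{-j}.$$

(ii) *Let $A=1$ and $N\ge X\ge2$. If all cells are required to have one given label, then*
$$\sum_{s\ge1}\frac1{s!}\sum_{\substack{\mathbf C:\,P_i\ge X\\P_1\cdots P_s=N}}\lambda(\mathbf C)\ll\frac1{\log X}.$$

*Proof.* The sum of $(\log P)^{\eta-1}$ over powers of two $P\le Y^6$ is $O_\eta((\log Y)^\eta)$. By (2), the left side of (i) is at most $(C_\eta j^\eta)^j/j!$, which is $O_\eta(2^{-j})$.

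For (ii), multiply by $\log N=\sum_i\log P_i$ and use symmetry. The last cell is determined by the others, and $\lambda(\mathcal C_s)\log P_s\ll1$. The product is therefore
$$\ll\exp\Big(\sum_{X\le P\le N}\lambda(\mathcal C)\Big)\ll\frac{\log N}{\log X}$$
by (2). ∎

## 4. Sums over arbitrary residue classes

In this section we prove Theorem 4. We may assume that $y$ is large and that all weights at powers of primes $p>y$ vanish. Put $L=(\log y)^2$. Let $z$ be the least power of two exceeding $L^B$, where $B=B(k)$ is large.

For arbitrary classes, condition (N) may fail. We first show that, for almost every $\mathfrak w$, only one rational number can be responsible.

**Lemma 4.** *Let $\mathcal W$ be a cell with $z\le W\le y$. There are a set $\mathcal W_0\subset\mathcal W$ of probability $O(z^{-1/2})$ and rational numbers $r(\mathfrak w)$, $\mathfrak w\in\mathcal W$, of height at most $e^L$, with the following property.*

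*Suppose that $\mathfrak w\notin\mathcal W_0$, $H(r)\le e^L$, $r\equiv\nu(\mathfrak w)\pmod w$ and $r\ne r(\mathfrak w)$. Then every cell $\mathcal V$ with $z\le V\le W^{1/2}$ has at most $V^{2/3}$ elements with $r\equiv\nu(\mathfrak v)\pmod v$.*

*Proof.* Two distinct rationals of height at most $e^L$ are congruent modulo at most $L$ primes exceeding $z$. Call such a rational $r$ *popular* for $\mathcal V$ if $r\equiv\nu(\mathfrak v)\pmod v$ for more than $V^{2/3}$ elements of $\mathcal V$. If there were $n=\lceil2V^{1/3}\rceil$ popular rationals, inclusion–exclusion would give
$$|\mathcal V|\ge nV^{2/3}-\tfrac12n^2L>V,$$
which is false. So the set $\mathcal R$ of rationals popular for some cell with $z\le V\le W^{1/2}$ has $O(W^{1/6})$ elements.

Let $\mathcal W_0$ consist of those $\mathfrak w$ for which two elements of $\mathcal R$ are congruent to $\nu(\mathfrak w)$. It has $O(W^{1/3}L)$ elements, and hence probability $O(z^{-1/2})$. If exactly one element of $\mathcal R$ is congruent to $\nu(\mathfrak w)$, take it as $r(\mathfrak w)$. Otherwise put $r(\mathfrak w)=0$. ∎

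*Proof of Theorem 4.* We have
$$R_y(\xi)-R_y([\xi])=\{\xi\}\sum_{\mathfrak d}a(\mathfrak d)d^{-2}\ll1.$$
After translating all classes by $-[\xi]$, we may therefore assume that $\xi=0$. Let $M\ge1$ be the maximum in the theorem.

Factor $\mathfrak d=\mathfrak{bm}$ as in Section 2. By (3), the terms with $m$ not square-free contribute $O((\log y)^\kappa/z)=O(1)$. By (3) and (4), those with $\omega(m)>\sqrt{\log y}$ or $b>y$ also contribute $O(1)$. Those with $m=1$ contribute $O((\log z)^\kappa)$.

It remains to estimate (5) with $1\le s\le\sqrt{\log y}$, $b\le y$ and cells of size at most $y$. We take $D=y(2y)^{\sqrt{\log y}}$. The rationals occurring in (N) then have height at most $Dy^3\le e^L$.

Fix $\mathfrak b$ and $\mathbf C$, and renumber the cells so that $P_1\le\dots\le P_s$. Put $\mathcal W=\mathcal C_s$, $\mathfrak w=\mathfrak p_s$ and $Y=W^{1/3}$. We discard the $\mathfrak w\in\mathcal W_0$, which changes the expectation in (5) by $O(z^{-1/2})$.

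Say that $\mathfrak p$ is *tied* to $\mathfrak w$ if $a(\mathfrak p)\neq0$ and $r(\mathfrak w)\equiv\nu(\mathfrak p)\pmod p$. Split the expectation according to the least $l$ such that $P_l>W^{1/2}$ or $\mathfrak p_l$ is not tied to $\mathfrak w$.

Suppose first that $P_l\le W^{1/2}$. Fix $\mathfrak p_1,\dots,\mathfrak p_{l-1}$ and absorb them into $\mathfrak b$. Put
$$\mathcal V=\mathcal C_l,\qquad Z=V,\qquad\mathbf U=(\mathcal C_{l+1},\dots,\mathcal C_{s-1}).$$
Let $\mathcal N$ consist of the pairs such that $\mathfrak w\notin\mathcal W_0$, the fixed primes are tied to $\mathfrak w$, and $\mathfrak v$ has non-zero weight but is not tied to $\mathfrak w$. Lemma 4 shows that (N) holds. The splitting places no condition on $\mathfrak u$, so Lemma 2 applies.

We combine it with the trivial bound $\mathbb P(\mathcal N)$. With $\eta=\varepsilon/400$,
$$\min\big(1,(\log Z)^2\Theta^{1/100}\big)\le(\log y)^{\varepsilon/2}\Theta^\eta .$$
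After averaging over the fixed primes, this part of the expectation is
$$\ll(\log y)^{\varepsilon/2}\,\Theta(\mathbf U;Y)^\eta\;\mathbb P(\mathfrak p_1,\dots,\mathfrak p_{l-1}\text{ are tied to }\mathfrak w)+z^{-1/200}.\tag{12}$$

If instead $P_l>W^{1/2}$, we take no cell $\mathcal V$ and put $\mathbf U=(\mathcal C_l,\dots,\mathcal C_{s-1})$. Then $\Theta\ge1$, and (12) is trivial.

We now sum over $l$, $\mathbf C$ and $\mathfrak b$. By (3), the terms $z^{-1/2}$ and $z^{-1/200}$ contribute $O(1)$ if $B$ is large. In each other term, the tuple is divided into $n$ cells carrying tied primes, $j$ cells forming $\mathbf U$, the cell $\mathcal W$, and at most one cell $\mathcal V$. These lists can be interleaved in $s!/(n!\,j!)$ ways, so the factor $1/s!$ becomes $1/(n!\,j!)$.

For fixed $\mathfrak w$, condition (S2) shows that the sum over $n$ and the tied primes is at most
$$\exp\Bigg(\sum_{\substack{z<p\le y\\ r(\mathfrak w)\text{ meets }p}}\frac{A+2k/p}{p}\Bigg)\ll M .$$
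The sum over $j$ and $\mathbf U$ is $O(1)$ by Lemma 3(i). The sums over $\mathcal V$ and $\mathcal W$ are each $O(\log\log y)$, and the sum over $\mathfrak b$ is $O((\log z)^\kappa)$. Hence
$$R_y(0)\ll(\log y)^{\varepsilon/2}(\log\log y)^{\kappa+2}M\ll(\log y)^\varepsilon M.\qquad∎$$

## 5. Error term estimate

We now consider a system that comes from a polynomial. Let $F\in\mathbb Z[t]$ be non-constant and without repeated roots, and number its rational roots in any order. We assume:

- **(P1)** $F(\nu_i(p^\gamma))\equiv0\pmod{p^\gamma}$ whenever $a_i(p^\gamma)\ne0$;
- **(P2)** for $p>k$, a class $\nu_i(p)$ of non-zero weight that contains the $n$-th rational root has label $i=n$;
- **(P3)** $A=1$ if $F$ has a rational root.

Let $\delta$ be the density of the primes modulo which $F$ has a root. Let $B$ be any sufficiently large constant. Implied constants may now also depend on $F$ and $B$. For large $x$, let $z$ be the least power of two exceeding $(\log x)^B$, and put
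$$\ell=\log\log x,\qquad Q=\exp((\log z)^2).$$
Let $\mathcal D$ be the set of $\mathfrak d=\mathfrak{bm}$ such that the sizes of the cells containing the distinct prime factors of $m$ have product at most $xz$. It contains every $\mathfrak d$ with $d\le xz$.

Our goal is to estimate
$$R(\xi)=\sum_{\mathfrak d\in\mathcal D}\frac{a(\mathfrak d)}d\,\psi\Big(\frac{\xi-\nu(\mathfrak d)}d\Big)$$
for an integer $\xi$ with $|\xi|\le2x$ whose distance from every rational root of $F$ is at least $x/2$.

Translate the classes by $-\xi$ and replace $F(t)$ by $F(\xi+t)$. We may then take $\xi=0$. The new polynomial has coefficients of size $x^{O(1)}$, and its rational roots have absolute value at least $x/2$. By (P1), applied to the numerator of $F(r)$,
$$H(r)\le x^8,\ F(r)\ne0\quad\Longrightarrow\quad r\text{ meets }O(\log x)\text{ primes}.\tag{13}$$

By (3), we may discard the terms with $m$ not square-free or $\omega(m)>(\log z)^2$, at a cost of $O(1)$. What remains is (5), restricted to tuples with
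$$s\le(\log z)^2,\qquad N:=P_1\cdots P_s\le xz .$$
For these tuples $m\le2^sN\le QN$. Let $P^*$ be the largest size in $\mathbf C$, with $P^*=1$ if $s=0$. Put $T=x/N$ if $F$ has a rational root, and $T=\infty$ otherwise. In both cases,
$$F\text{ has no rational root with }|r|<NT/2.\tag{14}$$

Our first bound for $\Sigma(\mathbf C)$ uses the small primes.

**Lemma 5.** *We have $\Sigma(\mathbf C)\ll\ell^{A\delta+\varepsilon}$. If $\log P^*\ge\ell^6$ and $T\ge Q^{10}$, then $\Sigma(\mathbf C)\ll\ell^\varepsilon$.*

*Proof.* Fix $\mathfrak m=\mathfrak p_1\cdots\mathfrak p_s$, and represent $\nu(\mathfrak m)$ by $\beta\in(-m,0]$. For $p\le z$, form a new system with the same weights and with classes $(\nu_i(p^\gamma)-\beta)\bar m$. The sum over $\mathfrak b$ in (5) equals $R_z(-\beta/m)$ for this system. A rational $r$ meets $p$ in the new system exactly when $\beta+mr$ meets $p$ in the old one. Since $[-\beta/m]=0$, Theorem 4 gives
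$$\sum_{\mathfrak b}\frac{a(\mathfrak b)}b\Psi(\mathfrak{bm})\ll\ell^{\varepsilon/2}\max_{H(r)\le Q}M_z(\beta+mr).\tag{15}$$
Only primes modulo which $F$ has a root occur in $M_z$. Thus $M_z\le(\log z)^{A\delta+o(1)}$, and the first assertion follows.

For the second, let $\mathcal W$ be a cell of size $W=P^*$. Write $\mathfrak m=\mathfrak m_0\mathfrak w$ and fix $\mathfrak m_0$. Put $I=[\ell^4]$. Call $\mathfrak w$ *exceptional* if its weight is non-zero and some $r'=\beta+mr$ with $H(r)\le Q$ meets at least $I$ primes $p\le z$. For every other $\mathfrak w$ of non-zero weight, the right side of (15) is $O(\ell^{\varepsilon/2}(\log I)^A)=O(\ell^\varepsilon)$.

Represent $\nu(\mathfrak m_0)$ by $\beta_0\in(-m_0,0]$. If $r$ has denominator $q\le Q$, then
$$r'=\beta_0+m_0n/q\quad\text{for an integer }n\text{ with }|n|\le4WQ.$$
If $r'$ meets $p\le z$, then $p\nmid q$, and $n$ lies in one of $k$ classes modulo $p$ determined by $q$ and $\mathfrak m_0$. Since $z^I\le W$, the number of $r'$ that make some $\mathfrak w$ exceptional is
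$$\ll WQ^2\,\frac1{I!}\Big(\sum_{p\le z}\frac kp\Big)^I\ll We^{-I}.$$

Each such $r'$ satisfies $|r'|\le2Q^2N<NT/2$, so $F(r')\ne0$ by (14). Also $r'\equiv\nu(\mathfrak w)\pmod w$, because $w>Q$. By (13), each $r'$ arises from $O(\log x)$ exceptional $\mathfrak w$. The exceptional set therefore has probability $O(e^{-I}(\log x)^2)$, and by (15) it contributes $O(1)$. ∎

Our second bound uses the large primes. From here on, $\eta=\varepsilon/(100(\kappa+2))$.

**Lemma 6.** *Choose cells $\mathcal U_1,\dots,\mathcal U_j,\mathcal V,\mathcal W$ at distinct positions of $\mathbf C$ with $V\le W^{1/2}$, and let $2\le Y\le W^{1/3}$. Assume that*

(a) *$\mathcal V$ and $\mathcal W$ have different labels, or*

(b) *$T\ge\max(Y^3,Q^{10})$.*

*If $\Sigma(\mathbf C)\ll M$ with $M\ge1$, then*
$$\Sigma(\mathbf C)\ll M\ell^\varepsilon\,\Theta(\mathbf U;Y)^\eta+z^{-1/300}.\tag{16}$$

*Proof.* By (4), the terms with $b>Q$ contribute $O(\ell^{O(1)}/z)$. For $b\le Q$, fix the primes from the cells not chosen and absorb them into $\mathfrak b$. We apply Lemma 2 with $L=2\log x$, $Z=z$ and $D=Q^2N$. We take $\mathcal N$ to be the set of pairs in which both weights are non-zero.

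The rationals in (N) have height at most $x^8$, so (13) verifies (N) for those that are not roots of $F$. In case (a), no rational root is congruent to both members of a pair in $\mathcal N$, by (P2). In case (b), we have $DY^2\le NT^{1/5+2/3}<NT/2$ when $T$ is finite, so no rational root lies in the range, by (14). Hence (N) holds.

Summing over $\mathfrak b$ gives
$$\Sigma(\mathbf C)\ll\ell^{\kappa+2}\Theta^{1/100}+z^{-1/300}.$$
Now use $\min(M,X)\le MX^{100\eta}$ with $X=\ell^{\kappa+2}\Theta^{1/100}$. ∎

Note that (16) is trivially true when $\Theta\ge1$. In that case no cell $\mathcal V$ is needed.

**Lemma 7.** *For $\xi$ as above, $R(\xi)\ll\ell^{\max(2,A\delta)+3\varepsilon}$.*

*Proof.* By (3), the terms $z^{-1/300}$ in (16) contribute $O(1)$ to (5). The term $s=0$ is covered by Lemma 5. We divide the other tuples into four classes.

*Class 1: $T\ge\max(P^*,Q^{10})$.* Let $\mathcal W$ be a largest cell and $Y=W^{1/3}$. If some cell has size at most $W^{1/2}$, take one such cell as $\mathcal V$. Let $\mathbf U$ consist of all remaining cells. Then (16) holds, either by (b) or because $\Theta\ge1$.

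Counting interleavings as in Section 4, we see that the sum of $\lambda(\mathbf C)\Theta^\eta/s!$ is at most
$$\sum_{j\ge0}\sum_{\mathcal W}\lambda(\mathcal W)\Big(1+\sum_{\mathcal V:\,V\le W}\lambda(\mathcal V)\Big)\frac1{j!}\sum_{\mathbf U:\,U_i\le W^2}\lambda(\mathbf U)\Theta(\mathbf U;W^{1/3})^\eta .\tag{17}$$
By (2) and Lemma 3(i), this is $O(\ell^2)$, and the part with $\log W<\ell^6$ is $O((\log\ell)^2)$. Lemma 5 allows $M=\ell^{A\delta+\varepsilon}$ in that part and $M=\ell^\varepsilon$ in the rest. So the class contributes $O(\ell^{A\delta+3\varepsilon}+\ell^{2+2\varepsilon})$.

In the remaining classes $F$ has a rational root, so $A=\delta=1$. Moreover $T<\max(P^*,Q^{10})$, which implies $N>x^{1/2}$ and $P^*\ge x^{1/(2s)}$.

*Class 2: the labels are not all equal.* If every size exceeds $(P^*)^{1/4}$, take a largest cell as $\mathcal W$ and no cell $\mathcal V$.

Otherwise, fix a smallest cell and a largest cell. If their labels differ, take them as $\mathcal V$ and $\mathcal W$. If their labels agree, some cell $\mathcal C$ has a different label. When $\mathcal C$ has size at most $(P^*)^{1/2}$, take it as $\mathcal V$ and the largest cell as $\mathcal W$. When it is larger, take it as $\mathcal W$ and the smallest cell as $\mathcal V$.

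In every case $W\ge(P^*)^{1/2}$, and $V\le W^{1/2}$ when $\mathcal V$ is present. Let $\mathbf U$ consist of all remaining cells, and let $Y=W^{1/3}$. Then (16) holds with $M=\ell^{1+\varepsilon}$, either by (a) or because $\Theta\ge1$.

We arrive again at (17), but now $x^{1/(4(j+2))}\le W\le x^2$. The sum of $\lambda(\mathcal W)$ over this range is $O(j+2)$. Hence (17) is $O(\ell)$, and the class contributes $O(\ell^{2+2\varepsilon})$.

*Class 3: the labels are all equal and $T<Q^{10}$.* Here $N$ is a power of two in $(xQ^{-10},xz]$, so it takes $O(\log Q)$ values. By Lemma 3(ii), the sum of $\lambda(\mathbf C)/s!$ is $O(\log Q/\log z)=O(\ell)$. By Lemma 5, the class contributes $O(\ell^{2+\varepsilon})$.

*Class 4: the labels are all equal and $Q^{10}\le T<P^*$.* Split the class into $O(\ell)$ ranges $T_0\le T<T_0^2$ with $T_0\ge Q^{10}$. In each range, call a cell *small* if its size is less than $T_0^{1/2}$.

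Let $\mathcal W$ be a largest cell and $Y=T_0^{1/3}$. Take one small cell as $\mathcal V$, if there is any, and let $\mathbf U$ consist of the other small cells. Since $\log P^*\ge(\log x)/(2s)\ge\ell^6$, Lemma 5 allows $M=\ell^\varepsilon$. Then (16) holds, either by (b) or because $\Theta=1$.

Once the small cells are fixed, the product of the other sizes takes $O(\log T_0)$ values. Lemma 3(ii) with $X=T_0^{1/2}$ shows that the sum over the other cells, with its factorial, is $O(1)$. The sum over $\mathbf U$ is $O(1)$ by Lemma 3(i), and the sum over $\mathcal V$ is $O(\ell)$. Summing over the ranges, the class contributes $O(\ell^{2+2\varepsilon})$. ∎

## 6. Multiplicative functions at polynomial arguments

It remains to express the function $G$ of Theorem 1 through a system. Let $F_0$ be the product of the distinct primitive irreducible factors of $f$. Call a prime *bad* if it divides the leading coefficient of $f$ or the discriminant of $F_0$. Let $F$ be $F_0$ multiplied by the product of the bad primes. Then $F$ has the same rational roots and the same density $\delta$ as $f$, and $F(n)\ne0$ for $n\ge1$.

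**Lemma 8.** *For some $k$ depending only on the $f_j$, $A$ and $C$, there is a system satisfying* (P1)–(P3) *such that*
$$G(n)=\sum_{\mathfrak d:\ n\equiv\nu(\mathfrak d)\ (\mathrm{mod}\ d)}\frac{a(\mathfrak d)}d\qquad(n\ge1).$$

*Proof.* We have $G(n)=\prod_pG_p(n)$, where $G_p(n)=\prod_jg_j(p^{\operatorname{ord}_pf_j(n)})$. It suffices to arrange that
$$G_p(n)=1+\sum_{\gamma,i}\frac{a_i(p^\gamma)}{p^\gamma}1_{n\equiv\nu_i(p^\gamma)}.\tag{18}$$
Labels that are not needed receive weight zero.

Suppose that $p$ is not bad. The roots of $F_0$ modulo $p$ are simple, so $F_0$ has at most $\deg F_0$ roots modulo $p^\gamma$. Each root belongs to a unique irreducible factor. That factor divides a unique $f_j$, say with multiplicity $l$. Give the root the weight
$$p^\gamma\big(g_j(p^{l\gamma})-g_j(p^{l(\gamma-1)})\big).$$
Then (18) follows by telescoping. By (G), the weight has absolute value at most $A+3C/p$ for $\gamma=1$ and at most $2C$ for $\gamma\ge2$. The rational roots are pairwise incongruent modulo $p$, so the labels can be chosen to satisfy (P2).

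Suppose that $p$ is bad. Let $n_\gamma$ be the least positive residue of $n$ modulo $p^\gamma$. Give the class of $n$ modulo $p$ the weight $p(G_p(n_1)-1)$. For $\gamma\ge2$, give its class modulo $p^\gamma$ the weight
$$p^\gamma\big(G_p(n_\gamma)-G_p(n_{\gamma-1})\big).$$
Again (18) follows by telescoping.

The orders of $f_j(n_\gamma)$ and $f_j(n_{\gamma-1})$ at $p$ are either equal or both at least $\gamma-1$. By (G), the weights are therefore bounded. If $p^{\gamma-1}\nmid F_0(n)$, these orders are equal for every $j$, and the weight vanishes. This proves (P1) at $p$. Since $F_0$ has no repeated root, Hensel's lemma bounds its number of roots modulo $p^{\gamma-1}$ independently of $\gamma$. So only boundedly many classes modulo $p^\gamma$ have non-zero weight.

There are finitely many bad primes, so all the conditions hold once $k$ is large enough. ∎

*Proof of Theorem 1.* Put $c=\sum_{\mathfrak d}a(\mathfrak d)/d^2$. This series converges absolutely and equals the product over $p$ of the mean values of $G_p$. We may assume that $x$ is large.

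Let $0\le\xi\le\xi'\le2x$ be integers. The number of $n\in(\xi,\xi']$ with $n\equiv\nu\pmod d$ is
$$\frac{\xi'-\xi}d+\psi\Big(\frac{\xi-\nu}d\Big)-\psi\Big(\frac{\xi'-\nu}d\Big).$$
We use this for $\mathfrak d\in\mathcal D$. All other moduli exceed $xz$. By (S1) and (P1), their contributions to $\sum G(n)$ and to $c(\xi'-\xi)$ are
$$\ll\frac1{xz}\sum_{n\le2x}\sum_{d\mid F(n)}k^{2\omega(d)}+x\sum_{d>xz}\frac{k^{2\omega(d)}}{d^2}\ll\frac{(\log x)^{C_1}}z ,$$
where $C_1$ depends only on $F$ and $k$. Here we used van der Corput's theorem [3] that $\sum_{n\le x}\tau(|F(n)|)^t\ll x(\log x)^{O_{F,t}(1)}$ for each fixed $t$. Taking $B\ge C_1$, we obtain
$$\sum_{\xi<n\le\xi'}G(n)=c(\xi'-\xi)+R(\xi)-R(\xi')+O(1).$$

Lemma 7 applies to $\xi=[x]$ and $\xi'=[x']$. If $f$ has no rational root, it also applies to $\xi=0$. Replacing $\varepsilon$ by $\varepsilon/3$ gives both assertions. ∎

## 7. Examples

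The binomial expansion shows that $(\sigma(n)/n)^\alpha$ and $(n/\varphi(n))^\alpha$ satisfy (G) with $A=\max(1,|\alpha|)$, for every complex $\alpha$.

*Proof of Theorem 2.* Apply Theorem 1 with $g_j(n)=\Phi_j(n)/n$ and $A=1$. For $X\ge16$, partial summation gives
$$\sum_{X<n\le2X}f(n)G(n)=c\int_X^{2X}f(t)\,dt+O\big(X^{\deg f}(\log\log X)^{2+\varepsilon}\big).$$
Sum this over $X=x/2,x/4,\dots$. The lower terms of $f$ contribute $O(x^{\deg f})$ to the integral. ∎

For instance, let $h\ge1$ be fixed, and let $\varrho(p)$ be the number of roots of $t^3+2$ modulo $p$. Then
$$\sum_{n\le x}\sigma(n)\sigma(n+h)=\frac56\Big(\sum_{d\mid h}\frac1{d^3}\Big)x^3+O\big(x^2(\log\log x)^{2+\varepsilon}\big),$$
$$\sum_{n\le x}\varphi(n)\varphi(n+1)=\frac{x^3}3\prod_p\Big(1-\frac2{p^2}\Big)+O\big(x^2(\log\log x)^{2+\varepsilon}\big),$$
$$\sum_{n\le x}\varphi(n^3+2)=\frac{x^4}4\prod_p\Big(1-\frac{\varrho(p)}{p^2}\Big)+O\big(x^3(\log\log x)^{2+\varepsilon}\big).$$
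The first main term is Ingham's. Since $\sigma(n)\gg n\log\log n$ infinitely often, the error term there is $\Omega(x^2\log\log x)$. The true power of $\log\log x$ in Ingham's problem therefore lies between $1$ and $2$.

*Proof of Theorem 3.* The upper bound is Theorem 1 with $A=\alpha$, applied to the single polynomial $f$.

For the lower bound, let $q$ be the product of the primes $p\le y$ modulo which $f$ has a root. Choose $n\in[q,2q)$ with $q\mid f(n)$. Then $\log\log n\le\log y+O(1)$, and
$$\frac{f(n)}{\varphi(f(n))}\ge\frac{\sigma(f(n))}{f(n)}\ge\prod_{p\mid q}\Big(1+\frac1p\Big)=(\log y)^{\delta+o(1)}.$$
Thus $E(x)$ jumps by at least $(\log\log n)^{\alpha\delta-o(1)}$ at $x=n$. Letting $y\to\infty$ completes the proof. ∎

For example, the exact exponent is $\alpha/2$ for $f(t)=t^2+1$ and $\alpha\ge4$. It is $2\alpha/3$ for $f(t)=t^3+2$ and $\alpha\ge3$.
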